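\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\hO}{\widehat O}
\newcommand{\E}{\mathbb E}

\title{Fully-Dynamic Minimum Spanning Forest in\\ $O(\log^{8/3}n)$ Expected Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a minimum spanning forest of an $n$-vertex graph can be maintained under edge insertions and deletions by a Las Vegas data structure that spends $O(\log^{8/3}n)$ expected time on every individual update. A variant handles each update in $O(\log^{11/3}n)$ time with probability at least $1-n^{-d}$, for any chosen constant $d$. Polylogarithmic worst-case time, with an unspecified exponent, was obtained only recently by Meierhans, Probst Gutenberg, and Yeh. Both of our bounds are below even the best published amortized bound, $O(\log^4n/\log\log n)$. We use no expander decompositions. Coalescing random walks turn a sparse graph into a dense one with small expected congestion. In a dense graph, the spanning forest of a random sample rarely changes, and this permits a rebuilding hierarchy with far fewer than $\log n$ levels.
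\end{abstract}

\section{Introduction}\label{sec:Intro}
In the fully-dynamic minimum spanning forest (MSF) problem, an edge-weighted graph on $n$ vertices starts out empty and is changed one edge at a time. After every insertion or deletion, we must report how its MSF has changed.

Frederickson~\cite{Fre} solved the problem in $O(\sqrt m)$ worst-case time per update on graphs with $m$ edges, and sparsification~\cite{EGIN} reduced this to $O(\sqrt n)$. Much better amortized bounds followed. Holm, de Lichtenberg, and Thorup~\cite{HLT} achieved $O(\log^4n)$, and Holm, Rotenberg, and Wulff-Nilsen~\cite{HRW} achieved $O(\log^4n/\log\log n)$. The best lower bound is $\Omega(\log n)$~\cite{PD}.

The first polynomial improvement in the worst case is due to Wulff-Nilsen~\cite{WN}. His Las Vegas structure takes $O(n^{1/2-c})$ time per update for a small constant $c>0$, in expectation and with high probability. Nanongkai, Saranurak, and Wulff-Nilsen~\cite{NSW} lowered this to $n^{o(1)}$, a bound that Chuzhoy et al.~\cite{CGLNPS} made deterministic. Building on the connectivity structure of Meierhans and Probst Gutenberg~\cite{MP}, Meierhans, Probst Gutenberg, and Yeh~\cite{MPY} then reached polylogarithmic worst-case time with high probability. Their structure relies on expander decomposition and worst-case expander pruning, and their theorem leaves the exponent unspecified.

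\subsection{Our results}
\begin{theorem}\label{Thm:Main}
Fully-dynamic MSF on $n$ vertices has a Las Vegas data structure in which every update takes $O(\log^{8/3}n)$ expected time. For every constant $d$, it also has a Las Vegas data structure in which every update takes $O(\log^{11/3}n)$ time with probability at least $1-n^{-d}$.
\end{theorem}
Neither bound is amortized. We break ties between weights by a fixed rule, so the answers are a function of the updates alone. The bounds therefore also hold against an adversary who chooses each update after seeing the earlier answers. As in~\cite{WN}, the adversary must learn nothing else about the random bits.

\paragraph{Dynamic connectivity:}
Keeping the MSF in a dynamic tree~\cite{ST} gives a Las Vegas connectivity structure with the same update bounds, an explicit spanning forest, and $O(\log n)$ worst-case query time.

\subsection{High-level description and overview of paper}
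An edge whose endpoints are joined by a path of lighter edges is not in the MSF, and we may set it aside until that path is damaged. We call a structure that sets edges aside in this way a \emph{filter}. Section~\ref{sec:Prelim} defines the filters we need. Section~\ref{sec:MSF} derives the expected bound from the first three components below.

\paragraph{The cut structure (Section~\ref{sec:Cut})}
Non-tree edges are kept in batches of geometrically increasing size, each with its own filter, and batches are rebuilt periodically. This outline goes back to the reduction to decremental MSF in~\cite{HLT} and is closest to the hierarchies of~\cite{MP,MPY}. It naturally costs three logarithmic factors: an update affects $\log n$ batches, it damages about $\log n$ paths in each, and every released edge takes part in $\log n$ rebuilds. If the tree changes only rarely, however, the ratio between batch sizes can be a large number $D$. Then there are only $\log n/\log D$ sizes.

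\paragraph{Filters for dense graphs (Section~\ref{sec:Dense})}
When the average degree is a large power of $D$, a rarely changing tree is available, namely the MSF of a random sample, as in Karger, Klein, and Tarjan~\cite{KKT}. To use the ratio $D$, we need a filter that keeps all but a $1/(2D)$ fraction of its edges set aside, however many deletions occur. We obtain one by repeatedly sliding edges along lighter edges onto fewer and fewer vertices. Sampled centers and the removal of parallel edges are familiar from spanners~\cite{BS,BKS}, and doubly exponential growth of the density is familiar from parallel connectivity~\cite{ASSWZ}.

\paragraph{From sparse to dense graphs (Section~\ref{sec:Walks})}
To raise the average degree to $D^{\Theta(1)}$, we move the endpoints of edges along random walks. The walks are coupled as in a voter model so that they end in few vertices, while each edge lies on only about $\log D$ of them in expectation. The relevance of low-congestion paths to worst-case updates was pointed out in~\cite{MP}. Choosing $\log D$ slightly below $\log^{2/3}n$ gives our bound.

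\paragraph{High probability (Section~\ref{sec:WHP})}
Following Bernstein, Forster, and Henzinger~\cite{BFH}, we run independent copies of the structure. Their reduction loses a factor $\log^2n$. We lose less by letting the copies share one time budget.

\section{Preliminaries}\label{sec:Prelim}
Throughout, $n$ is the number of vertices of the input graph and is assumed to be large. Logarithms are binary, and $\hO(\cdot)$ hides a factor $(\log\log n)^{O(1)}$. Auxiliary graphs are multigraphs with at most $n^3$ vertices and edges. The edges present in a graph have distinct weights. A \emph{port} is one of the two ends of an edge.

We use a Word-RAM that can draw a uniform integer from a range of size $n^{O(1)}$ in constant time. Input weights are only compared. An \emph{integer weight} has $O(\log n)$ bits. Ordered sets of such integers support updates and searches in $\hO(1)$ worst-case time~\cite{AT}, so they can be sorted in $\hO(1)$ time per element.

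An expected bound for a data structure always refers to a single operation in an arbitrary fixed sequence of operations. Each substructure that we create gets fresh random bits, and the operations it receives will not depend on those bits. We may therefore condition on its input and apply its guarantees.

A \emph{filter} for a dynamic graph $H$ gives each edge the status \emph{exposed} or \emph{hidden} and reports all changes of status. The endpoints of a hidden edge must be joined in $H$ by a path of lighter edges. Loops may always be hidden. We need two kinds of filters, both for integer weights.

A \emph{$(K,R,C,t)$-batch filter}, where $C\ge1$, is given a graph with $m$ edges and at most $2m/K$ vertices, and it supports deletions. We require that
\begin{enumerate}
\item it is built in $\hO(m)$ expected time,
\item in expectation, a deletion takes time at most $t$ and causes at most $C$ changes of status, and
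\item after $k$ deletions, the expected number of exposed edges is at most $m/(2R)+2Ck/R$.
\end{enumerate}

Let $\ell$ be an integer with $\sqrt{\log n}\le\ell\le\lceil\log n\rceil$, and let $D=2^\ell$. An \emph{$\ell$-filter with update time $U\ge1$} supports insertions and deletions on a fixed set of $N$ vertices. With $M$ denoting the current number of edges, we require that
\begin{enumerate}
\item it is built in $\hO(M+ND^2)$ expected time,
\item in expectation, an update takes time at most $U$ and causes $O(1)$ changes of status, and
\item at any time, the expected number of exposed edges is at most $M/D+ND^9$.
\end{enumerate}
Since $M\le n^3$, exposing every edge gives a $\lceil\log n\rceil$-filter with update time $O(1)$. We call it the \emph{trivial filter}.

\section{The MSF Structure}\label{sec:MSF}
A \emph{cut structure} maintains a spanning tree $T$ on $N$ vertices and a set of \emph{stored} edges outside $T$. It has three operations.
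\begin{description}
\item[\texttt{Store}$(g)$, \texttt{Remove}$(g)$:] add $g$ to the stored edges, or remove it from them. An edge that is stored again counts as a new edge.
\item[\texttt{Exchange}$(e)$:] Here $e\in T$. The caller may repeatedly ask for the lightest stored edge between the two components of $T-e$, and may remove that edge. Finally the caller names an edge $f$ between these components that is not stored, and $T$ becomes $T-e+f$.
\end{description}

The next three theorems are proved in Sections~\ref{sec:Cut}, \ref{sec:Walks}, and~\ref{sec:Dense}, respectively.

\begin{theorem}\label{Thm:Cut}
Let a $(K,R,C,t)$-batch filter be given, with $R\ge2$. Put $L=\lceil\log n/\log R\rceil$ and $Z=KR^2$. Let \texttt{Store} and \texttt{Remove} have size $1$, and let an \texttt{Exchange} have size $Z$ plus the number of edges it removes. If $R=2$ or the weights are integers, there is a cut structure in which an operation of size $x$ takes $\hO(xL(t+CL))$ expected time, plus $O(RL\log n)$ for an \texttt{Exchange}. It can be initialized with $M$ stored edges of integer weight in $\hO(M)+O(NR\log n)$ expected time.
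\end{theorem}

\begin{theorem}\label{Thm:Walks}
Given an $\ell$-filter with update time $U$, there is a $(K,2,C,t)$-batch filter with $K=\hO(1)$, $C=\hO(\ell)$, and $t=\hO(\ell U)$.
\end{theorem}

\begin{theorem}\label{Thm:Dense}
Let $\varphi=(1+\sqrt5)/2$ and $\gamma=\log_\varphi2<1.441$. Let $\ell\ge\sqrt{\log n}$, $\ell'\ge2\ell$, and $L=(\log n)/\ell$. Given an $\ell'$-filter with update time $U'$, there is an $\ell$-filter with update time $\hO\big(L(\ell'/\ell)^\gamma(L+U')\big)$.
\end{theorem}

The following lemma uses only the first two of them.

\begin{Lem}\label{Lem:MSF}
Given an $\ell$-filter with update time $U$, the MSF of an initially empty multigraph on $N$ vertices can be maintained in $\hO(\ell\log n\,(\log n+U))$ expected time per update, after $O(N\log n)$ preprocessing time.
\end{Lem}
\begin{proof}
Add a root vertex, joined to every other vertex by a permanent edge heavier than all real edges. Let $T$ be the minimum spanning tree of the resulting graph. Its real edges form the MSF. We keep $T$ in a dynamic tree~\cite{ST}, and we store all non-tree edges in the cut structure given by Theorems~\ref{Thm:Cut} and~\ref{Thm:Walks}.

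To insert $g$, find the heaviest edge $e$ on the tree path between its endpoints. If $e$ is lighter than $g$, store $g$. Otherwise exchange $e$ for $g$ and store $e$. To delete a non-tree edge, remove it. To delete a tree edge $e$, call \texttt{Exchange}$(e)$, remove the lightest stored edge across the cut, and use it as $f$.

Each update makes $O(1)$ operations of size $\hO(1)$, and they are determined by the update sequence. As $L=\lceil\log n\rceil$, the bound follows.
\end{proof}

With the trivial filter, Lemma~\ref{Lem:MSF} gives $\hO(\log^3n)$ expected update time. The proof of Theorem~\ref{Thm:Dense} uses this as a subroutine.

\paragraph{Proving the expected bound of Theorem~\ref{Thm:Main}:}
Let $(x_0,x_1,x_2,x_3)=(0,\,0.032,\,0.111,\,0.336)$ and $\ell_i=\lceil\log^{1-x_i}n\rceil$. Start with the trivial $\ell_0$-filter and apply Theorem~\ref{Thm:Dense} three times. If the $\ell_{i-1}$-filter has update time $\hO(\log^{x_i}n)$, then the $\ell_i$-filter has update time $\hO(\log^{u_i}n)$, where $u_i=2x_i+\gamma(x_i-x_{i-1})$. We have
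\[
u_1<0.1102<x_2,\qquad u_2<0.3359<x_3,\qquad u_3<0.997.
\]
Thus there is an $\ell_3$-filter with update time $O(\log n)$. Lemma~\ref{Lem:MSF} now gives expected update time $\hO(\log^{2.664}n)$, which is $O(\log^{8/3}n)$.

\section{The Cut Structure}\label{sec:Cut}
In this section we prove Theorem~\ref{Thm:Cut}.

\subsection{Tours and batches}
The \emph{tour} is a closed walk that traverses each edge of $T$ once in each direction. We write it as a sequence and insert a \emph{marker} for each vertex at one of its visits. A port is located at the marker of its vertex. A \emph{gap} is the place between two consecutive elements.

To replace $e$ by $f$, it suffices to cut the sequence at the gaps next to the two traversals of $e$ and at the gaps preceding the markers of the endpoints of $f$. The $O(1)$ resulting intervals are concatenated in a new order, with the traversals of $f$ instead of those of $e$. We keep the tour in an $(R,2R)$-tree in which each node knows its offset within its parent. The position of an element is then found in $O(L)$ time, and the tour is rearranged in $O(R\log n)$ time. An edge crosses the cut of $T-e$ if and only if exactly one of its ports lies between the two traversals of $e$. This is tested in $O(L)$ time.

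A \emph{batch} is created from a set of $m$ stored edges, its \emph{members}. Sort their ports by position and divide the list into \emph{pieces} of at least $K$ and fewer than $2K$ consecutive ports. If $2m<K$, there is a single piece. Regard the pieces as vertices and the members as edges between them, weighted by their ranks within the batch, and build a batch filter for this graph. With a single piece, all members are loops and are simply hidden.

A piece \emph{spans} the interval of the tour from its first to its last port. When the tour is cut at a gap inside this interval, the piece \emph{breaks}, and all members with a port in it are \emph{ejected}. An ejected edge is deleted from the filter but remains a member. Unbroken pieces always span intervals of the current tour, and no gap lies inside two such intervals of one batch. Hence an \texttt{Exchange} ejects $O(K)$ edges from each batch.

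Each batch keeps its ports in tour order in a balanced tree, with the differences between consecutive positions and their subtree sums. In $O(\log n)$ time we can find the piece spanning a gap, or apply a rearrangement of the tour. One traversal yields the current positions of all ports of the batch.

A batch \emph{covers} a member that is not ejected and is hidden by its filter. Every stored edge keeps a list of its batches and a count of those that cover it. The \emph{pool} is the list of stored edges covered by no batch.

\subsection{Operations}
\texttt{Store} adds the edge to the pool. \texttt{Remove} deletes it from the pool, its batches, and their filters.

\texttt{Exchange}$(e)$ first breaks the pieces spanning the gaps next to the traversals of $e$. Each edge that is in the pool, or enters it during the operation, is tested against the cut. Those that cross it are kept in a priority queue by weight until they are removed, and queries are answered with the minimum of this queue. Once $f$ is named, we break the pieces at the remaining gaps and rearrange the tour.

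\paragraph{Rebuilding:}
Let $J=3L$, so that $R^J\ge n^3$. Each batch has a \emph{class} in $\{0,\ldots,J\}$. A clock starts at a uniformly random $\omega\in\{0,\ldots,ZR^J-1\}$. After each operation is completed, the clock advances by the size of that operation. If it thereby reaches or passes a new multiple of $Z$, let $j\le J$ be largest such that it reaches or passes a new multiple of $ZR^j$. We then perform a \emph{rebuild of index $j$}:
\begin{enumerate}
\item Dissolve all batches of class less than $j$. If $j=J$, dissolve class $J$ too.
\item For $i=j,j-1,\ldots,0$, create a batch of class $i$ from those edges currently in the pool that are not members of a batch of class $i$.
\end{enumerate}
The structure is initialized by a rebuild of index $J$.

An edge is a member of at most one batch in each class. For $i<J$, a new \emph{$i$-epoch} starts with each rebuild of index greater than $i$, and a new $J$-epoch starts with each rebuild of index $J$. The operations since the start of the current $i$-epoch have total size less than $ZR^{i+1}$. In particular, each class has at most $R$ batches.

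\subsection{Correctness}
\begin{Lem}\label{Lem:Lightest}
Whenever the caller of \texttt{Exchange}$(e)$ makes a query, the lightest stored edge across the cut, if there is one, is in the pool.
\end{Lem}
\begin{proof}
An unbroken piece spans a walk in $T-e$, so all its ports are on the same side of the cut. Suppose that a batch covers a crossing edge $g$. The two pieces of $g$ are joined by a path of lighter members that are not ejected, and all pieces on this path are unbroken. One of these members crosses the cut, so $g$ is not the lightest.
\end{proof}
The answers thus do not depend on our random bits. Fix the operations and $\omega$. This fixes the times at which batches are created and dissolved. Once the members and pieces of a batch are known, it also fixes the deletions that its filter will receive, and their order. So the guarantees of the batch filter apply.

\subsection{Performance}
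An \emph{arrival} is the event that an edge is stored, is ejected, or changes from hidden to exposed in some batch. Put $W=CL$. A removal causes at most $J+1$ deletions from filters, and the ejections of an \texttt{Exchange} cause $O(KRL)$. Hence an operation of size $x$ causes $O(xL)$ deletions from filters. In expectation, these take $O(xLt)$ time and there are $O(xW)$ arrivals.

\begin{Lem}\label{Lem:Sizes}
Fix $\omega$ and a moment between operations. Let $M_i$ be the sum of the initial sizes of the current batches of class $i$. Then $\E[M_i]=O(WZR^{i+1})$, and the pool has expected size $O(WZ)$.
\end{Lem}
\begin{proof}
Step 2 of a rebuild ensures the following.
\begin{quote}
$(*)$ Once a rebuild has processed class $i$, each stored edge that is not covered in a class above $i$ is a member of a batch of class $i$.
\end{quote}
Consider the pool at that moment. By $(*)$, each of its edges is exposed or ejected in class $i$. The current $i$-epoch has had at most $R^{i+1}$ exchanges. So class $i$ has had $O(KR\cdot R^{i+1})=O(ZR^i)$ ejections, and at most $ZR^{i+1}$ removals. By the third property of batch filters, the expected size of the pool is at most
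\begin{equation}\label{eq:pool}
\E[M_i]/(2R)+O(CZR^i).
\end{equation}

Now let $i<J$. The first batch of an $i$-epoch is the pool left after class $i+1$ was processed, so~\eqref{eq:pool} for class $i+1$ bounds its expected size. Consider an edge in a later batch of the epoch. It was not yet a member in class $i$. By $(*)$, at the preceding rebuild of index at least $i$ it was either not stored or covered above class $i$. No batch above class $i$ has been dissolved since then, so the edge has had an arrival in this epoch. The later batches therefore have total expected size $O(WZR^{i+1})$.

Writing $\sigma_i$ for the supremum of $\E[M_i]$ over time, we get
\[
\sigma_i\le\sigma_{i+1}/(2R)+O(WZR^{i+1}),\qquad \sigma_J\le R^J.
\]
Downward induction gives $\sigma_i=O(WZR^{i+1})$. By~\eqref{eq:pool} for $i=0$, the pool has expected size $O(WZ)$ after a rebuild. The operations since the last rebuild have total size less than $Z$, so they add $O(WZ)$ more edges in expectation.
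\end{proof}

Consider an operation of size $x$. In expectation, $O(W(Z+x))$ edges are in the pool or enter it before any rebuild. For an \texttt{Exchange} we have $x\ge Z$, so the crossing tests and the priority queue cost $\hO(xWL)$. Here a queue operation costs $\hO(1)$ for integer weights and $O(\log n)=O(L)$ for $R=2$. Updating the tour and the port lists costs $O(RL\log n)$.

Suppose that $\omega$ is such that the operation triggers a rebuild of index $j$. We need the positions and the weight order of the edges in the pool after step 1. For edges that were already in the pool, we query the positions in $O(L)$ time each. For the others, we read them from the dissolved batches, whose total expected size is $O(WZR^j)$. Positions and integer weights are sorted in $\hO(1)$ time per element. If $R=2$, we instead sort the old pool by comparing weights, and merge it with the sorted member lists of the dissolved batches in order of increasing class.

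By~\eqref{eq:pool}, the later pools in step 2 also have total expected size $O(WZR^j)$. So the rebuild takes expected time
\[
\hO\big(WZR^j+WL(Z+x)\big).
\]
Over the choice of $\omega$, a rebuild of index at least $j$ occurs with probability at most $\min\{1,x/(ZR^j)\}$. Summing over $j$, the expected rebuilding time is $\hO(xWL)=\hO(xCL^2)$.

At initialization, one traversal of the tour gives all positions, and the expected batch sizes fall by a factor $2R$ per class. This gives the stated initialization time and proves Theorem~\ref{Thm:Cut}.

\section{Filters for Dense Graphs}\label{sec:Dense}
In this section we prove Theorem~\ref{Thm:Dense}. Let $D=2^\ell$, $D'=2^{\ell'}$, and $\rho=\ell'/\ell$. Note that $D$ exceeds every fixed power of $\log n$, and that $D'\ge D^2$.

\subsection{Sliding edges}
\begin{Lem}\label{Lem:Slide}
Given an $\ell'$-filter with update time $U'$, there is a $(D^6,D,C,t)$-batch filter with $C=O(\rho^\gamma)$ and $t=\hO(\rho^\gamma U')$.
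\end{Lem}

Let $H$ have $m$ edges and at most $2m/D^6$ vertices. Hide its loops and orient the other edges arbitrarily to get $H_0$. The orientations are only used for bookkeeping; paths ignore them.

Let $F_0=F_1=1$ and $F_{s+2}=F_{s+1}+F_s$. Put $q_s=D^{-2F_s}$ and $b_s=D^2/q_s$. Let $V_0=V_1=V(H)$, and let $V_{s+2}$ contain each vertex of $V_{s+1}$ independently with probability $q_s$. By induction,
\begin{equation}\label{eq:Vs}
\E|V_s|\le 2m/D^{4+2F_s}.
\end{equation}
Let $S$ be the least index with $F_S\ge5\rho$. Then $2^S=O(\rho^\gamma)$ and $\E|V_S|\le m/(D')^{10}$.

We maintain graphs $H_0,\ldots,H_S$. Every edge of $H_s$ has its tail in $V_s$ and its head in $V_{s+1}$. \emph{Stage $s$} receives the insertions and deletions of $H_s$ and produces those of $H_{s+1}$, as follows.

\paragraph{Groups:}
An edge of $H_s$ is a \emph{leader} if it is the lightest edge with its tail and head. A leader that belongs to no group is \emph{waiting}. After each update of an edge with tail $u$, with probability $1/b_s$, all waiting edges with tail $u$ form a new \emph{group}. An edge stays in its group until it is deleted, even if it stops being a leader. The edges of a group have distinct heads, and groups never gain edges.

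\paragraph{Guides and copies:}
Let $g=(u,v)$ belong to a group. Its \emph{guide} is the heaviest edge $(u,z)$ currently in the group that is lighter than $g$ and has $z\in V_{s+2}$. If the guide exists, $H_{s+1}$ contains the \emph{copy} $(v,z)$ of $g$, with the weight of $g$. When an edge is deleted, so is its copy. The edges that it guided inherit its guide, if it had one. Their old copies are deleted, and their new copies are inserted.

\paragraph{Status:}
We run the $\ell'$-filter on $H_S$, whose vertex set is $V_S$. Each edge of $H_0$ starts a chain of copies. It is hidden if the last edge of the chain is a non-leader of some $H_s$ with $s<S$, or is a hidden edge of $H_S$. Otherwise it is exposed.

To build the structure, we insert the edges of $H_0$ into stage $0$ one by one, and then build the $\ell'$-filter on the resulting $H_S$.

\begin{proof}[Proof of Lemma~\ref{Lem:Slide}]
The endpoints of the copy of an edge $h$ are joined in $H_s$ by $h$ and its guide, and neither is heavier than $h$. Suppose that the endpoints of the copy $(v,z)$ of $g=(u,v)$ are joined in $H_{s+1}$ by edges lighter than $g$. Then $v$ and $z$ are joined by such edges in $H_s$. Using the guide of $g$, so are $v$ and $u$. A non-leader has a lighter parallel edge. Induction along the chain shows that we have a filter.

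To analyze stage $s$, condition on its input and on $V_0,\ldots,V_{s+1}$. The groups are independent of the choice of $V_{s+2}$. We obtain three facts.
\begin{enumerate}
\item[(a)] An update adds at most one waiting edge. So a tail has at most $b_s$ waiting edges in expectation, and an update puts at most one edge into a new group in expectation.
\item[(b)] A given edge has its head in $V_{s+2}$ with probability $q_s$. In that case it guides the following edges of its group, up to and including the next one with its head in $V_{s+2}$. Since heads are distinct, it guides at most $q_s\cdot(1/q_s)=1$ edge in expectation.
\item[(c)] For the same reason, a group has at most $1/q_s$ edges without a guide in expectation.
\end{enumerate}
By (a), an insertion into $H_s$ causes at most one insertion into $H_{s+1}$ in expectation. It causes no deletion. By (a) and (b), a deletion from $H_s$ causes at most two deletions and two insertions in expectation. Suppose that a deletion from $H$ causes $d_s$ deletions and $u_s$ updates in total in $H_s$, in expectation. Then $d_{s+1}\le2d_s$ and $u_{s+1}\le u_s+3d_s$, so $u_s\le3\cdot2^s$.

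A stage keeps its edges in an ordered set of triples (tail, head, weight), and each group in a sorted linked list. By (a) and (b), it processes an update in $\hO(1)$ expected time, causing $O(1)$ expected changes of status. Adding the cost of the $\ell'$-filter gives $C=O(2^S)$ and $t=\hO(2^SU')$. The expected building time is $\hO(Sm+\E|V_S|(D')^2)=\hO(m)$.

It remains to count the exposed edges at a given time. By (a) and~\eqref{eq:Vs}, stage $s$ has at most $b_s\E|V_s|\le2m/D^2$ waiting edges in expectation. It receives at most $4\cdot2^sm$ expected updates over its whole life, and so it forms at most $4\cdot2^sm/b_s$ groups in expectation. By (c), these contain at most $4\cdot2^sm/D^2$ expected edges without a guide. Finally, $H_S$ never has more than $m$ edges, so its filter exposes at most $2m/D'$ in expectation. The total is $O(2^Sm/D^2)$, which is at most $m/(2D)$.
\end{proof}

\subsection{Sampling}
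We now construct the $\ell$-filter for a graph on $N$ vertices. Loops are hidden and otherwise ignored. Every other edge is \emph{sampled} with probability $p=D^{-8}$ when it appears. Using Lemma~\ref{Lem:MSF} with the trivial filter, we maintain the minimum spanning tree $T$ of the sampled edges and the root edges.

Call an unsampled edge \emph{heavy} if its endpoints are joined by lighter sampled edges, and \emph{light} otherwise. The hidden edges will all be heavy, so we have a filter. They are the stored edges of a cut structure for $T$, obtained from Theorem~\ref{Thm:Cut} and Lemma~\ref{Lem:Slide}. For this structure, $R=D$ and $Z=D^8=1/p$.

\paragraph{Updates:}
An inserted edge is exposed. If it is sampled and changes $T$, we perform the corresponding \texttt{Exchange} without removals. Heavy edges stay heavy.

A deleted edge is removed from the cut structure if it is stored. If it is an edge $e$ of $T$, let $f$ be its replacement in $T$. We call \texttt{Exchange}$(e)$ and remove and expose all stored crossing edges lighter than $f$. These are now light. The other stored edges are still heavy. This is clear for an edge that does not cross the cut. For a crossing edge heavier than $f$, it holds because the endpoints of $e$ are joined in the new tree by edges no heavier than $f$.

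Once every $N/p$ updates, with a uniformly random offset, we \emph{sweep}: we test all exposed unsampled edges, and we hide and store those that are heavy. A test is a path-maximum query in $T$, which takes $O(1)$ time after $O(N\log n)$ preprocessing.

At initialization, we insert the sampled edges one by one, test all other edges, and initialize the cut structure with the heavy ones. This takes $\hO(M+ND^2)$ expected time.

\begin{Lem}\label{Lem:Sample}
At any time, the expected number of light edges is at most $N/p$. A deletion turns at most one heavy edge light in expectation.
\end{Lem}
\begin{proof}
The first claim is the sampling lemma of~\cite{KKT}. Reveal the coins in order of increasing weight. Each edge that joins two components of the sample revealed so far is sampled with probability $p$, and at most $N-1$ such edges are sampled.

For the second claim, the deleted edge $e$ matters only if it is sampled, which has probability $p$. Condition on this, and reveal the other coins in the same order. Call an edge \emph{critical} if its endpoints are joined by the lighter sampled edges, but not by those other than $e$. This is decided before its own coin is revealed. Once a critical edge is sampled, the endpoints of $e$ are joined without $e$, and no later edge is critical. So at most $1/p$ edges are critical in expectation.
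\end{proof}

Fix the offset. After a sweep, at most $N/p$ unsampled edges are exposed in expectation, and each update until the next sweep adds at most one in expectation. So the expected number of exposed edges is at most $pM+2N/p\le M/D+ND^9$. Over the choice of the offset, an update triggers a sweep with probability $p/N$. Sweeps therefore contribute $O(1)$ expected time and $O(1)$ expected calls to \texttt{Store} per update.

It follows that an update causes $O(1)$ expected changes of status. It causes an \texttt{Exchange} with probability at most $p$, so its operations on the cut structure have total expected size $O(1)+pZ=O(1)$. These operations are determined by the input, the sample, and the offset. By Theorem~\ref{Thm:Cut}, they take expected time
\[
\hO\big(L(\rho^\gamma U'+\rho^\gamma L)\big)+O(pDL\log n).
\]
The last term is $O(1)$, and so is the expected time $p\cdot\hO(\log^3n)$ for maintaining $T$. This proves Theorem~\ref{Thm:Dense}.

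\section{From Sparse to Dense Graphs}\label{sec:Walks}
In this section we prove Theorem~\ref{Thm:Walks}. We use a static procedure, called a \emph{pass}, which does one of three things with each edge $g$ of a graph $H$.
\begin{itemize}
\item It \emph{certifies} $g$, by finding a walk of lighter edges between its endpoints.
\item It \emph{moves} $g$. From each endpoint it finds a walk of lighter edges to a vertex called a \emph{hub}, and it creates a copy of $g$, with the same weight, between these two hubs.
\item It \emph{loses} $g$.
\end{itemize}
Walks, certificates, and copies are represented by \emph{records}. Each record has $O(1)$ prerequisites, which are edges of $H$ or earlier records. A record \emph{depends} on the edges that it can reach through prerequisites. The certificate or copy of $g$ will depend on $g$ and on all edges of its walks.

\begin{Lem}\label{Lem:Pass}
Let $H$ have $N$ vertices and at most $m$ edges, sorted by weight, and let $1\le r\le k$ be integers. There is a pass that takes $O(m+kN)$ time such that
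\begin{enumerate}
\item the expected number of hubs is at most $Nk^{-r}$,
\item $\E[\mathrm{lost}]\le8\,\E[\mathrm{certified}]+8m/k+4k^5N$, and
\item for each edge, the expected number of records that depend on it is $O(r)$.
\end{enumerate}
\end{Lem}

\subsection{Coalescing walks}
Certify all loops and leave them out of the rest of the pass. Put $q=1/(4k^2)$, $b=4k^3$, and $w=4k^4$. At each vertex, list the ports by increasing weight and divide them into \emph{windows} of $w$ consecutive ports. The last window may be smaller. A window $X$ that is not the first at its vertex has a predecessor $X^-$ with exactly $w$ ports. For a port $a$, let $X(a)$ be the window containing the \emph{other} port of the same edge.

For $i=0,\ldots,r$, we define a walk $P_i(X)$ that starts at the vertex of $X$. If $i=0$ or $X$ is a first window, the walk has no edges. In round $i\ge1$, the \emph{color} of a port $a$ is the last vertex of $P_{i-1}(X(a))$. The round \emph{marks} each vertex independently with probability $q$. It then does the following for each non-first window $X$.
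\begin{enumerate}
\item Draw $b$ ports from $X^-$, uniformly and independently. A draw is \emph{solitary} if no other draw has its color.
\item If the first draw is solitary and some solitary draw has a marked color, the \emph{winner} is the earliest such draw. Otherwise the winner is the first draw.
\item If the winner is $a$, let $P_i(X)$ be the edge of $a$ followed by $P_{i-1}(X(a))$. This takes one record.
\end{enumerate}
By induction, all edges of $P_i(X)$ are lighter than all edges with a port in $X$.

A port is a \emph{duplicate} in round $i$ if a lighter port of its window has the same color. We choose one round $i^*\in\{1,\ldots,r\}$ uniformly and independently, and certify every edge that has a duplicate port $a$ in that round. To do so, pair $a$ with the nearest lighter port $a'$ of its color in its window. The certificate is the edge of $a'$, followed by $P_{i^*-1}(X(a'))$, followed by $P_{i^*-1}(X(a))$ in reverse.

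The hubs are the vertices marked in at least $r/2$ rounds. An uncertified edge with ports in windows $X$ and $Y$ is moved if both $P_r(X)$ and $P_r(Y)$ end in hubs. Otherwise it is lost.

There are at most $2m/w$ non-first windows. Equal colors are detected with an array indexed by the vertices. So the rounds take $O(r(N+bm/w))=O(m+kN)$ time, and certifying and moving take $O(m)$ time.

\subsection{Analysis}
Let $\mathcal F_i$ denote the outcome of the first $i$ rounds. A non-first window \emph{misses} in round $i$ if the color of its winner is not marked in that round.

\begin{Lem}\label{Lem:Winner}
Given $\mathcal F_{i-1}$, the winner of $X$ in round $i$ is uniform in $X^-$. If $X^-$ has $\delta$ duplicates in this round, then $X$ misses with probability at most $2\delta/w+2/k$.
\end{Lem}
\begin{proof}
Condition on the $b$ draws but not on their order. A non-solitary draw wins exactly when it comes first, which has probability $1/b$. Solitary draws have distinct colors, which are marked independently. By symmetry, they share the remaining probability equally. So each draw wins with probability $1/b$, and the winner is uniform.

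A miss requires that the first draw is not solitary, or that it is solitary and no solitary color is marked. In the former case, either its port is drawn again, or it is one of the at most $2\delta$ ports sharing a color with another port of $X^-$. This has probability at most $b/w+2\delta/w$. Given $z$ solitary draws, the latter case has probability $(z/b)(1-q)^z\le1/(qb)$. Finally, $b/w=1/(qb)=1/k$.
\end{proof}

The \emph{trace} of $P_i(X)$ is the sequence of windows $X_i=X,X_{i-1},\ldots$, where $X_{j-1}=X(a)$ for the winner $a$ of $X_j$ in round $j$. It stops at index $0$ or at a first window. Let $n_{i,j}(Y)$ be the number of windows $X$ for which the trace of $P_i(X)$ has $X_j=Y$.

\begin{Lem}\label{Lem:Mass}
For $j\le i$ and every window $Y$, we have $\E[n_{i,j}(Y)\mid\mathcal F_j]\le1$. For every edge $e$, the expected number of windows $X$ with $e\in P_i(X)$ is at most $2i/w$.
\end{Lem}
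\begin{proof}
We use downward induction on $j$, starting from $n_{i,i}(Y)=1$. By the inductive hypothesis, $\E[n_{i,j-1}(Y)\mid\mathcal F_j]$ is at most the number of winners $a$ in round $j$ with $X(a)=Y$. At most $w$ ports $a$ have $X(a)=Y$. Each can win for at most one window, and given $\mathcal F_{j-1}$ it does so with probability at most $1/w$. This proves the first claim.

It follows that, for each $j\le i$, each of the two ports of $e$ is the round-$j$ winner on at most $1/w$ of the walks $P_i(X)$ in expectation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:Pass}]
A vertex is a hub with probability at most $2^rq^{r/2}=k^{-r}$, which gives the first part.

For the second part, let $\bar\delta$ be the expected number of duplicates in round $i^*$. An edge has two ports, so $\bar\delta\le2\,\E[\mathrm{certified}]$. All winners along the trace of $P_r(X)$ have the same color, namely the last vertex of that walk. This vertex is therefore a hub unless the trace stops early or contains more than $r/2$ misses.

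By Lemma~\ref{Lem:Mass}, at most $rN$ traces stop early in expectation. Whether a window misses in round $j$ is determined by $\mathcal F_j$. So by Lemmas~\ref{Lem:Winner} and~\ref{Lem:Mass}, all traces together have at most
\[
r\left(\frac{2\bar\delta}{w}+\frac{2m}{w}\cdot\frac2k\right)
\]
misses in expectation. Hence at most $(4\bar\delta+8m/k)/w$ traces have more than $r/2$ misses in expectation. A window whose walk does not end in a hub accounts for at most $w$ lost edges. This gives $\E[\mathrm{lost}]\le4\bar\delta+8m/k+wrN$, as required.

For the third part, fix $e$ and apply the second claim of Lemma~\ref{Lem:Mass}. In expectation, at most $\sum_i2i/w\le1$ walk records and at most $1+2r$ copies depend on $e$. Also, at most $2+2r$ ports $a$ in expectation belong to $e$ or have $e\in P_{i^*-1}(X(a))$. Each port takes part in at most two certificates.
\end{proof}

\subsection{The batch filter}
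Let $k_0=\lceil\log\log n\rceil$, $k_1=\lceil\log^2n\rceil$, $K=k_0^6$, and $D=2^\ell$. Let $H$ have $m$ edges and at most $2m/K$ vertices.

A \emph{run} on a set of $m'\le m$ edges consists of two passes. The first has $k=r=k_0$. It leaves at most $2mk_0^{-k_0}\le2m/k_1^6$ hubs in expectation. The second is applied to the graph of hubs and copies, with $k=k_1$ and $r=10\ell$. It leaves $o(m/D^{10})$ hubs in expectation. A run takes $O(m)$ expected time. Conditioning on the first pass shows that $O(k_0\ell)$ records of the two passes depend on any given edge of $H$ in expectation.

By the second part of Lemma~\ref{Lem:Pass}, a run satisfies $\E[\mathrm{lost}]\le8\,\E[\mathrm{certified}]+o(m)$. Since $\mathrm{certified}\le m'-\mathrm{lost}$, we get $\E[\mathrm{lost}]\le\frac89m'+o(m)$. We perform $24$ runs, the first on all edges and each later one on the edges lost by its predecessor. As $(8/9)^{24}<1/16$, at most $m/8$ edges are lost by the last run in expectation. These are exposed permanently.

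Let $H'$ be the union of the graphs of hubs and copies produced by the second passes. It has at most $m$ edges, and at most $m/D^{10}$ vertices in expectation. We build the given $\ell$-filter on $H'$ in $\hO(m)$ expected time.

When an edge of $H$ is deleted, we \emph{kill} the records that depend on it by following reverse pointers. This takes time linear in the number of dependent records. Killed copies are deleted from $H'$, so the deletions from $H'$ do not depend on the random bits of the $\ell$-filter. An edge of $H$ is hidden if it has a live certificate, or a live copy in $H'$ that the $\ell$-filter hides.

Each endpoint of a live copy of $g$ is joined to the corresponding endpoint of $g$ by surviving edges lighter than $g$. Hence a path of lighter live copies between the endpoints of such a copy yields a walk of lighter edges between the endpoints of $g$. This applies both to certificates of second passes and to hidden edges of $H'$, so we have a filter.

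A deletion kills $\hO(\ell)$ records in expectation. This gives $C=\hO(\ell)$ and $t=\hO(\ell U)$. After $k$ deletions, the expected number of exposed edges is at most $m/8+2m/D+Ck\le m/4+Ck$. This proves Theorem~\ref{Thm:Walks}.

\section{Bounds With High Probability}\label{sec:WHP}
\begin{Lem}\label{Lem:WHP}
Suppose that a Las Vegas data structure takes expected time at most $\mu\ge1$ on each update, and that its answers are determined by the updates. For any constant $d$ and any sequence of $n^{O(1)}$ updates, $O(\log n)$ independent instances of it can be scheduled so that each update is answered in $O(\mu\log n(\log\log n)^2)$ time with probability at least $1-n^{-d}$.
\end{Lem}

Number the updates $0,\ldots,2^J-1$, where $J=O(\log n)$. We use $r=J+\lceil d\log n\rceil$ instances. Each executes the updates in order, can be suspended at any instruction, and logs its answers and instruction counts. Let $B$ be the least power of two with $B\ge8er$, and let $\Gamma=r+B\log B$.

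A \emph{block} is a dyadic interval $P=[a,a+2^j)$ of update numbers. Put $s(P)=a-|P|+1$. If $P$ has parent $Q$, let $I(P)$ be the set of updates in $(s(Q),s(P)]$, so that $|I(P)|\le2|P|$. Along the path from the root to a leaf $\{\tau\}$, these sets partition the updates $0,\ldots,\tau$.

Each block has a set $A(P)$ of instances. For the root, it contains all of them. Otherwise, call an instance in $A(Q)$ \emph{$y$-slow} if it needs more than $y|P|\mu$ instructions for $I(P)$. Take the first $y\in\{1,2,4,\ldots,B\}$ for which the number of $y$-slow instances is zero or at least $B/y$. We obtain $A(P)$ from $A(Q)$ by dropping the $y$-slow instances.

The \emph{job} of $P$ finds $A(P)$ by trying the values of $y$ in turn. For each $y$, it runs every instance in $A(Q)$ until it has finished $I(P)$ or has spent $y|P|\mu$ instructions on it. We say that the job \emph{claims} these instructions. Those already executed by other jobs are not repeated. Passing from $y$ to $2y$ involves fewer than $B/y$ instances, so the job claims at most $\Gamma|P|\mu$ instructions.

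If $I(P)$ is empty, then $P$ starts at $0$, all instances are in $A(P)$, and no job is needed. Otherwise the job is released at update $s(P)$ and is due at update $a$. At each update we spend a fixed budget on released jobs, earliest due date first, with ties going to the larger block. A job thus starts only after the job of its parent has finished.

Once the job of $\{\tau\}$ is done, any instance in $A(\{\tau\})$ has the answer to update $\tau$. If this set is empty, we run one instance until it has the answer. That only executes instructions early, and it does not affect the sets $A(P)$.

\begin{proof}[Proof of Lemma~\ref{Lem:WHP}]
We first bound the probability that $A(\{\tau\})$ is empty. If $k>0$ instances are dropped at a block $P$, each of them needs more than $(B/k)|P|\mu$ instructions for $I(P)$. For a fixed instance, this has probability at most $2k/B$ by Markov's inequality. The instances are independent. So the probability that $k_1,\ldots,k_J$ instances are dropped at the blocks on the path to $\{\tau\}$, where $\sum_jk_j=r$, is at most
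\[
\frac{r!}{\prod_jk_j!}\prod_j\left(\frac{2k_j}{B}\right)^{k_j}\le\left(\frac{2er}{B}\right)^r\le4^{-r}.
\]
There are at most $2^{r+J}$ such vectors, so $A(\{\tau\})$ is empty with probability at most $2^{J-r}\le n^{-d}$.

Let $\Delta=\lceil\log(rJ)\rceil$. We next show that the blocks contained in a block $Q$ together claim $O(\Delta\Gamma|Q|\mu)$ distinct instructions. Those of size at least $h=|Q|/2^\Delta$ claim at most $(\Delta+1)\Gamma|Q|\mu$. Call the remaining ones \emph{small}. A small block lies in a block $P$ of size $h$. It claims only instructions of instances in $A(P)$, for updates after $s(P)$ and up to the end of $P$.

Fix an instance, and let $P^*$ be the last block of size $h$ in $Q$ whose set contains it. If there is none, no small block claims its instructions. Its instructions for the updates in $(s(Q),s(P^*)]$ are already claimed on the path from $Q$ to $P^*$. Among small blocks, its instructions for later updates can be claimed only inside $P^*$ and the block of size $h$ preceding it. Those small blocks claim at most $2J\Gamma h\mu$ instructions. Summing over the $r$ instances gives at most $2\Gamma|Q|\mu$, which proves the claim.

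Finally, suppose that a job misses its due date $\tau_2$. Take the longest interval $[\tau_1,\tau_2]$ in which the whole budget was spent on jobs due by $\tau_2$. These jobs were released no earlier than $\tau_1$. If the interval has length $\lambda$, their blocks have size at most $\lambda$ and start inside it. They therefore lie in at most two blocks of size less than $2\lambda$, and they claim $O(\Delta\Gamma\lambda\mu)$ distinct instructions. There are $O(\lambda)$ of these jobs, each with $O(r\log B)$ bookkeeping. A sufficiently large budget of $O(\Delta\Gamma\mu)=O(\mu\log n(\log\log n)^2)$ per update thus gives a contradiction.
\end{proof}

To allow arbitrarily many updates, we start a new scheduled structure every $n^2$ updates, in the standard way (see~\cite{BFH}). Over the next $n^2$ updates, we initialize it and go through all vertex pairs at a constant rate. We insert the edges that we find, and forward the updates of pairs already visited. The new structure then takes over. Each structure receives $O(n^2)$ updates, at most $O(1)$ per input update, and they are determined by the input.

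Applying Lemma~\ref{Lem:WHP} with $\mu=\hO(\log^{2.664}n)$ gives $\hO(\log^{3.664}n)=O(\log^{11/3}n)$ time with high probability. This completes the proof of Theorem~\ref{Thm:Main}.

\section{Concluding Remarks}\label{sec:Concl}
We have obtained $O(\log^{8/3}n)$ expected time, and $O(\log^{11/3}n)$ time with high probability, for each update of a fully-dynamic MSF. Applying Theorem~\ref{Thm:Dense} more often improves the exponents only in the third decimal place. Closing the gap to the $\Omega(\log n)$ lower bound will need further ideas.

Our structure is randomized in an essential way. An edge supports few walks in expectation, but in any given outcome some edges may support very many. Whether polylogarithmic worst-case update time can be achieved deterministically remains open.

\end{document}
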